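\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\oR}{\overline{\mathcal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

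\title{Prym--Torelli for admissible covers of high gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $\neq 2$. The Prym variety $P(\kappa)$ of a connected \'etale double cover $\kappa:\tX\ra X$ of a smooth curve of genus $g$ is a principally polarized abelian variety of dimension $g-1$. Beauville \cite{B1} extended the construction to nodal curves and obtained a proper morphism of stacks
$$
pr_g:\oR_g\lra\cA_{g-1},
$$
whose image is the closure of the Prym locus. We call $\kappa$ {\it admissible} if $\tX$ is stable and $\kappa$ is the quotient by an involution which fixes exactly the nodes and does not exchange their branches. This includes the \'etale covers of smooth curves. The other points of $\oR_g$ yield only jacobians and products.

Over the complex numbers $pr_g$ is generically injective for $g\geq 7$ (\cite{FS}, \cite{K}, \cite{W}, \cite{De1}). Donagi's tetragonal construction shows that it is never injective. He conjectured that for smooth curves this construction is the only cause, and pointed out that other phenomena occur at the boundary \cite[Conjecture 6.5.1]{Do}. The conjecture was studied for tetragonal curves by Debarre \cite{De2} and for general bielliptic curves by Naranjo \cite{N}, and Verra \cite{V} disproved it for plane sextics. The main theorem of Izadi and Lange \cite{IL} asserts that $pr_g$ fails to be injective at covers of curves of arbitrarily high Clifford index.

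We prove that the opposite is true, on all of $\oR_g$ and in every characteristic $\neq 2$. (The step of \cite{IL} which fails is identified in Remark \ref{remIL}.) To state the result we define the {\it gonality} of a stable curve $X$ as
$$
\gon X=\min\Big(\deg f+\tfrac12\,c(Y)\Big).
$$
Here $Y$ runs through the partial normalizations of subcurves of $X$ such that each connected component of $Y$ has positive arithmetic genus, $c(Y)$ is the number of smooth points of $Y$ lying over nodes of $X$, and $f:Y\ra\bP^1$ is a morphism taking at least two values. For irreducible $X$ this is the least degree of a torsion-free sheaf of rank one with two independent sections. If $n$ nodes separate $X$ into two connected curves of positive genus, then $\gon X\leq n$.

\begin{theorem}\label{thm01}
Let $\kappa:\tX\ra X$ be an admissible cover of a stable curve of genus $g\geq 7$ with $\gon X\geq 7$.
\begin{itemize}
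\item[(a)] For any $\kappa'\in\oR_g$, every isomorphism of principally polarized abelian varieties $P(\kappa')\simeq P(\kappa)$ is induced by a unique isomorphism of covers.
\item[(b)] The map $pr_g$ is a closed immersion over a neighbourhood of $P(\kappa)$. In particular the closure of the Prym locus in the stack $\cA_{g-1}$ is smooth at $P(\kappa)$.
\item[(c)] The singular locus of the theta divisor of $P(\kappa)$ has dimension $g-7$.
\end{itemize}
\end{theorem}

The curve $X$ may have any number of nodes and components. For instance, the theorem applies to all nodal plane curves of degree $\geq 8$, hence to the discriminants of conic bundles (Corollary \ref{corplane}). Complex plane curves of large degree were considered earlier by Debarre \cite{De3}.

For smooth curves we obtain the optimal bound.

\begin{theorem}\label{thm02}
Assertions {\rm (a), (b), (c)} also hold if $X$ is smooth of genus $g\geq 11$ and $\gon X\geq 5$.
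\end{theorem}

The examples of Donagi and Verra show that neither $5$ nor $11$ can be lowered. We do not know whether, for large $g$, the bound $7$ can be replaced by $5$ for singular curves as well.

The idea of recovering a cover from the singularities of the theta divisor $\Xi$ goes back to Welters \cite{W} and Debarre \cite{De1}. We combine it with the Fourier transform, which Beilinson and Polishchuk \cite{BP} used to prove the Torelli theorem for jacobians. The transform of a suitable line bundle on $\tX$ is a sheaf $E$ of rank two on $\Xi$. Up to a twist, $\Lambda^2E$ is an ideal sheaf which can be read off from $\Xi$ outside codimension $7$, and a vanishing theorem allows us to pass from $\Lambda^2E$ back to $E$. The complexes used here are familiar from the theory of Pfaffian ideals \cite{JP} and of rank two bundles on hypersurfaces \cite{KRR}.

\section{\bf Summary of known results}\label{secknown}

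\subsection{}
The following facts are proved in \cite{M2} and \cite[Sections 3 and 5]{B1}. Let $\kappa:\tX\ra X$ be admissible with involution $\sigma$. Put $P=P(\kappa)$ and $p=g-1$. Then $\omega_{\tX}=\kappa^*\omega_X$, and
$$
P^+=\{L\in\Pic\tX \mid \Nm L\simeq\omega_X,\ h^0(L)\text{ even}\}
$$
is a torsor under $P$. The determinantal divisor $\{h^0>0\}$ on $P^+$ equals $2\Xi$, where $\Xi$ defines the principal polarization. Pull-back to the normalization is an isogeny from $P$ onto a product of Prym varieties, one for each component $X_i$ of $X$, of dimension $\frac12\deg\omega_X|_{X_i}>0$. The cotangent space of $P$ is the space $H^0(\omega_{\tX})^-$ of anti-invariant forms, and these are regular on the normalization.

If $\kappa'\in\oR_g$ is not admissible, then $P(\kappa')$ is a jacobian or a non-trivial product \cite[Theorem 5.4]{B1}. For $p\geq4$ the singular locus of its theta divisor therefore has dimension $\geq p-4$.

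\subsection{}
Let $\cL$ be a Poincar\'e bundle on $\tX\times P^+$ whose restrictions $\cL_x$ to $\{x\}\times P^+$ are algebraically trivial, and let $q$ be the projection to $P^+$. Put
$$
E=R^1q_*\cL,\qquad K=Rq_*\cL[1].
$$
Thus $K$ is a resolution $F_1\ra F_0$ of $E$ by vector bundles, placed in degrees $-1$ and $0$. For $L\in P^+$ consider the map
$$
\mu_L:\Lambda^2H^0(L)\lra H^0(\omega_{\tX})^-,\qquad s\wedge t\longmapsto s\,\sigma^*t-t\,\sigma^*s.
$$

\begin{proposition}[Mumford]\label{proppf}
Near $L$ the complex $K$ is represented by a skew-symmetric matrix $M$ of size $h^0(L)$ which vanishes at $L$. Its Pfaffian is an equation of $\Xi$, and its differential at $L$ is, up to a scalar, the transpose of $\mu_L$.
\end{proposition}

\begin{proof}
We recall the argument of \cite{M1} and \cite{H}, which applies to nodal curves and to families. Let $D$ be the pull-back of a sufficiently ample effective divisor in the smooth locus of $X$. The sum of the residues of $s\,\sigma^*s$ is a nondegenerate quadratic form on $W=H^0(L(D)/L(-D))$. The subspaces $W_1=H^0(L(D))$ and $W_2=H^0(L/L(-D))$ are maximal isotropic. As $L$ varies, $K$ is the complex $W_1\ra W/W_2$. Since $h^0(L)$ is even, $W_1$ and $W_2$ locally have a common isotropic complement, so $W_1$ is the graph of a skew form on $W_2$. Splitting off its nondegenerate part gives $M$. Its determinant defines $2\Xi$, and its differential is given by cup product.
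\end{proof}

In particular $E$ is a Cohen--Macaulay $\cO_\Xi$-module. Define closed subsets of $\Xi$ by
$$
V=\{L\mid h^0(L)\geq4\},\qquad
\Exc=\{L\mid \mu_L(s\wedge t)=0\text{ for some }s\wedge t\neq0\}.
$$
These are the {\it stable} and the {\it exceptional} singularities. By the proposition, $\Sing\Xi=V\cup\Exc$, and $E$ is locally free of rank two on $\Xi\setminus V$. Codimensions will always be taken in $P^+$.

\begin{lemma}\label{lemhess}
Outside $\Exc$, the locus $\{h^0=n\}$ has codimension $\geq 2n-3$. At a point $L\notin\Exc$ with $h^0(L)=4$, the Hessian of a local equation of $\Xi$ has rank $\geq5$.
\end{lemma}

\begin{proof}
The tangent space to the locus is annihilated by the image of $\mu_L$. Since $\bP(\ker\mu_L)$ misses a Grassmannian of dimension $2n-4$, the rank of $\mu_L$ is at least $2n-3$. For $n=4$ the kernel is zero or a non-isotropic line for the Pfaffian form. So the Hessian is the pull-back, under a surjection, of this form of rank $6$ or of its restriction to a nondegenerate hyperplane.
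\end{proof}

\subsection{}\label{subsecAP}
Consider the morphism
$$
\psi:\tX\lra\Pic^0(P^+),\qquad x\longmapsto\cL_x.
$$
Under the polarization, and up to sign and translation, this is the Abel--Prym map $x\mapsto\cO(x-\sigma x)$ on the smooth locus of $\tX$. This is classical for smooth curves and follows in general by specialization. As $x$ tends to a node, $\cO(x-\sigma x)$ tends to the trivial bundle reglued by $-1$ at that node, because $(u+a)/(u-a)$ takes the value $-1$ at $u=0$. The codifferential of $\psi$ is evaluation of anti-invariant forms. In particular $\psi$ is finite and its image generates $\Pic^0(P^+)$.

Take a point $L_0\in P^+$ as origin. If $\Phi$ denotes the Fourier transform, which is an equivalence of derived categories \cite{Mu}, then
\begin{equation}\label{eqFM}
E\simeq\Phi(\psi_*L_0)[1].
\end{equation}
Tensoring $E$ by an element of $\Pic^0(P^+)$ corresponds to translating $\psi_*L_0$.

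\section{\bf The exceptional singularities}

\begin{lemma}\label{lemhalf}
Let $Y$ be a nodal curve, not necessarily connected. The pairs $(A,G)$, where $A$ is a globally generated line bundle and $G$ is an effective divisor of degree $e$ in the smooth locus with $A^2(G)\simeq\omega_Y$, form a family of dimension $\leq e/2$.
\end{lemma}

\begin{proof}
Let $S$ be a smooth locally closed family of such pairs on which $h^0(A)$ is constant. A tangent vector to $S$ is a pair $(v,u)\in H^1(\cO_Y)\times H^0(\cO_G(G))$ such that the coboundary of $u$ is $-2v$. So it is determined by $u$.

Choose $a\in H^0(A)$ vanishing nowhere on $G$. Since $a$ extends in the direction $v$, the class $v$ annihilates $a\cdot H^0(\omega_Y\otimes A^{-1})$. Hence $u$ annihilates the image of this space in $H^0(\omega_Y|_G)=H^0(\cO_G(G))^*$. As $\omega_Y\otimes A^{-1}(-G)\simeq A$, this image has dimension
$$
h^0(\omega_Y\otimes A^{-1})-h^0(A)=\tfrac12\deg\omega_Y-\deg A=e/2.
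$$
Therefore $\dim S\leq e-e/2$.
\end{proof}

\begin{proposition}\label{propexc}
For every admissible cover, $\dim\Exc\leq p-\gon X$.
\end{proposition}

\begin{proof}
Let $s,t\in H^0(L)$ be independent with $s\,\sigma^*t=t\,\sigma^*s$. Let $X_0$ be the union of the components of $X$ over which both vanish identically. Let $Y$ be obtained from the union of the other components by normalizing the nodes over which both vanish. Denote by $\tY\ra Y$ the induced cover, and by $R\subset\tY$ the set of the $c=c(Y)$ smooth points lying over nodes.

The base divisor of the pencil $\langle s,t\rangle$ on $\tY$ lies in the smooth locus and has the form $R+F$ with $F\geq0$. The function $s/t$ is invariant, so it defines a morphism $f:Y\ra\bP^1$, of degree $d$ say. It takes at least two values because $s$ and $t$ are independent. With $A=f^*\cO(1)$ and $G=\kappa_*F$ we have
$$
L|_{\tY}\simeq\kappa^*A\,(R+F),\qquad\text{hence}\qquad A^2(G)\simeq\omega_Y,
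$$
since $\omega_X$ pulls back to $\omega_Y(\kappa_*R)$. In particular each connected component of $Y$ has positive genus, and $d+c/2\geq\gon X$.

There are finitely many possibilities for $Y$ and $d$. The pair $(A,G)$ determines $L|_{\tY}$ up to finitely many choices, and the kernel of $P\ra\Pic\tY$ has dimension $\frac12\deg\omega_X|_{X_0}$. By Lemma \ref{lemhalf}, the bundles $L$ with given $Y$ and $d$ form a family of dimension at most
\begin{equation}\label{eqexc}
\tfrac12(\deg\omega_Y-2d)+\tfrac12\deg\omega_X|_{X_0}=p-d-c/2.
\end{equation}
This proves the assertion.
\end{proof}

\section{\bf The complexes $\Lambda^2K$ and $S^2K$}\label{seccx}

In this section we assume $p\geq6$ and
\begin{itemize}
\item[(H)] there is an open set $U\subset P^+$, with complement of codimension $\geq7$, such that the Hessian of $\Xi$ has rank $\geq5$ at each point of $U\cap\Sing\Xi$.
\end{itemize}
This is a condition on $(P^+,\Xi)$ alone, so the results apply to every admissible cover with this Prym variety.

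By (H), $\Sing\Xi$ has codimension $\geq5$. Hence $\Xi$ is normal and locally factorial \cite[XI, 3.14]{SGA}. Moreover $\Pic P^+\ra\Pic\Xi$ is an isomorphism by the Grothendieck--Lefschetz theorem \cite[XII, 3.6]{SGA}, whose hypothesis $H^i(\cO_\Xi(-n\Xi))=0$ for $i=1,2$ and $n>0$ holds in any characteristic. So the determinant of $E$ on $\Xi\setminus V$ is the restriction of a unique line bundle $\lambda$ on $P^+$.

We have $\omega_{\tX}\otimes\cL^{-1}\simeq\sigma^*\cL\otimes q^*\beta$ for some $\beta\in\Pic^0(P^+)$. Relative duality gives
\begin{equation}\label{eqdual}
K^\vee\simeq K[-1]\otimes\beta.
\end{equation}
On $\Xi\setminus V$ this says that $E^*(\Xi)\simeq E\otimes\beta$. Hence $\lambda$ is algebraically equivalent to $\cO(\Xi)$.

The complex $K\otimes K$ is the direct sum of the complexes
\begin{align*}
\Lambda^2K&=[\,S^2F_1\ra F_1\otimes F_0\ra\Lambda^2F_0\,],\\
S^2K&=[\,\Lambda^2F_1\ra F_1\otimes F_0\ra S^2F_0\,],
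\end{align*}
placed in degrees $-2,-1,0$.

\begin{lemma}\label{lemtri}
There are exact triangles
\begin{gather}
\lambda(-\Xi)|_\Xi\,[1]\lra S^2K\lra S^2E,\label{eqS}\\
S^2E(-\Xi)[1]\lra\Lambda^2K\lra\Lambda^2E.\label{eqL}
\end{gather}
\end{lemma}

\begin{proof}
The cohomology in degree $0$ is as stated, and there is none in degree $-2$. The cohomology of $K\otimes K$ in degree $-1$ is the kernel of $F_1\otimes E\ra F_0\otimes E$, so it is a reflexive $\cO_\Xi$-module. Off $V$, the complex $K$ is locally multiplication by an equation of $\Xi$ on a free module of rank two. There this cohomology is $E\otimes E(-\Xi)$, the summand $\Lambda^2E(-\Xi)$ belonging to $S^2K$ and the summand $S^2E(-\Xi)$ to $\Lambda^2K$. This gives \eqref{eqS}.

By \eqref{eqS}, $S^2E$ has projective dimension $\leq3$ over $\cO_{P^+}$. So it has depth $\geq2$ along $V$ and is reflexive on $\Xi$. This gives \eqref{eqL}.
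\end{proof}

Let $\kappa'$ be a second admissible cover with the same pair $(P^+,\Xi)$, possibly equal to $\kappa$. We mark the objects attached to it with a prime.

\begin{proposition}\label{proplift}
For every $\alpha\in\Pic^0(P^+)$ the natural map
$$
\Hom_{D(P^+)}(\Lambda^2K,\Lambda^2K'\otimes\alpha)\lra\Hom_U(\Lambda^2E,\Lambda^2E'\otimes\alpha)
$$
is bijective.
\end{proposition}

\begin{proof}
Let $N$ be an ample line bundle on $P^+$, and let $C$ be a tensor product of $n$ factors equal to $K$ or $K'$. Then $C[-n]$ is the direct image of a line bundle on a product of $n$ curves with $P^+$, algebraically trivial along $P^+$. Projecting to the product of curves first, we find
$$
H^i(P^+,C\otimes N^{-1})=0\qquad\text{for } i<p-n.
$$
Together with \eqref{eqdual} and $p\geq6$ this gives
\begin{align*}
\Hom(\Lambda^2K,\,S^2K'\otimes N^{-1}[i])&=0\qquad\text{for } i\leq3,\\
\Hom(\Lambda^2K,\,N^{-1}|_\Xi\,[i])&=0\qquad\text{for } i\leq4.
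\end{align*}
For the second line we have resolved $N^{-1}|_\Xi$ by $N^{-1}(-\Xi)\ra N^{-1}$.

For a bounded complex of vector bundles in degrees $\geq-a$, restriction to $U$ is bijective on $H^i$ for $i\leq5-a$, since the complement of $U$ has codimension $\geq7$. We have $a=2$ in the first line and $a=1$ in the second, so both vanishings hold on $U$. Likewise the source of the map in the statement may be computed on $U$.

Now \eqref{eqS} for $\kappa'$ yields
$$
\Hom_{D(U)}(\Lambda^2K,\,S^2E'(-\Xi)\otimes\alpha[i])=0\qquad\text{for } i\leq2.
$$
By \eqref{eqL} for $\kappa'$, morphisms on $U$ from $\Lambda^2K$ to $\Lambda^2K'\otimes\alpha$ are thus the same as morphisms from $\Lambda^2K$ to the sheaf $\Lambda^2E'\otimes\alpha$. These factor uniquely through $\Lambda^2E$.
\end{proof}

At a point of $V\cap U$ the divisor $\Xi$ has multiplicity two, so the matrix $M$ has size $4$. We give $V\cap U$ the scheme structure defined by the ideal $I$ generated by the entries of $M$. The image of $\Lambda^2E\ra\lambda|_\Xi$ is then $I\cdot\lambda|_\Xi$. Let $T$ be the kernel of this map on $U$.

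\begin{lemma}\label{lemlocal}
At each point of $V\cap U$ the ideal $I$ depends only on $\Xi$, and one of the following holds:
\begin{itemize}
\item[(i)] $V$ is a complete intersection of codimension $6$, and $T=0$;
\item[(ii)] $V$ is smooth of codimension $5$, and $T$ is a line bundle on $V$.
\end{itemize}
Moreover $T$ is a direct summand of $\Lambda^2E|_U$.
\end{lemma}

\begin{proof}
Let $(\cO,\fm)$ be the completed local ring of $P^+$ at the point. Write $E$ as the cokernel of $M:F^*\ra F$, and regard $M$ as an element of $\Lambda^2F$. In a basis $e_1,\dots,e_6$ which is orthonormal for the Pfaffian form, $M=\sum m_ie_i$, and $\theta=\sum m_i^2$ is an equation of $\Xi$. Since units are squares, we may take $\theta$ to be any prescribed equation.

Choose derivations $\partial_1,\dots,\partial_5$ on whose span the Hessian of $\theta$ is nondegenerate. The ring $\overline\cO=\cO/(\partial_1\theta,\dots,\partial_5\theta)$ is regular. The vectors $\partial_jM$ span a nondegenerate hyperplane modulo $\fm$, so we may assume that $\partial_jm_6\in\fm$ and that the matrix $(\partial_jm_i)_{i,j\leq5}$ is invertible. From $\partial_j\theta=2\sum m_i\partial_jm_i$ we get $m_1,\dots,m_5\in\fm\, m_6$ in $\overline\cO$. Hence $\theta\overline\cO=m_6^2\overline\cO$. So $I$ is the inverse image of the unique principal ideal of $\overline\cO$ whose square is $\theta\overline\cO$. This proves the first assertion.

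The module $\Lambda^2E$ is the quotient of $\Lambda^2F$ by $\mathfrak{gl}(F)\cdot M$. Since $\mathfrak{sl}_4=\mathfrak{so}_6$, this means
$$
\Lambda^2E=\cO^6\big/\big\langle\textstyle\sum m_ie_i,\ m_ie_j-m_je_i\big\rangle,
$$
and the map to $\lambda|_\Xi$ sends $e_i$ to $m_i$. If $m_6\neq0$ in $\overline\cO$, the $m_i$ form a regular sequence and $\Lambda^2E=I/(\theta)$. This is case (i).

Otherwise $\cO/I=\overline\cO$, and $m_6=\sum_{i\leq5}a_im_i$ with $a_i\in\fm$. After an orthogonal change of basis over $\cO$ we have $m_6=0$. Then $\Lambda^2E=I/(\theta)\oplus(\cO/I)e_6$, which is case (ii). The first summand is the annihilator of $T$ under the product $\Lambda^2E\otimes\Lambda^2E\ra\Lambda^4E=\cO/I$. So the splitting is defined globally on $U$.
\end{proof}

\begin{corollary}\label{corsix}
Case {\rm (ii)} does not occur. Thus $\Lambda^2E\otimes\lambda^{-1}\simeq I\cdot\cO_\Xi$ on $U$.
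\end{corollary}

\begin{proof}
By Proposition \ref{proplift}, the projection onto $T$ lifts to an idempotent endomorphism of $\Lambda^2K$. Suppose that $V$ has a component of codimension $5$, and let $(\cO,\fm)$ now be the local ring of $P^+$ at its generic point. Over $\cO$ we obtain a decomposition $\Lambda^2K=C_1\oplus C_2$ with $H^0(C_1)=\fm/(\theta)$ and $H^0(C_2)=\cO/\fm$. These modules have projective dimensions $4$ and $5$.

Each $C_i$ is represented by free modules in degrees $-2,-1,0$. The modules $H^{-1}(C_i)$ are reflexive over the factorial ring $\cO/(\theta)$, and their ranks add up to $3$. So one of them is $0$ or $\cO/(\theta)$. The corresponding module $H^0(C_i)$ then has projective dimension $\leq3$, a contradiction.
\end{proof}

\begin{corollary}\label{corclass}
Let $\xi=[\Xi]$. The closure of the cycle $[V\cap U]$ is numerically equivalent to $\xi^6/45$.
\end{corollary}

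This agrees with the formula of De Concini and Pragacz \cite{DP} for smooth curves.

\begin{proof}
By \eqref{eqFM}, $K$ is the transform of a sheaf on a curve. So numerically its Chern character has no terms of codimension $>1$, and $\ch K=2\xi$. It follows that $\ch\Lambda^2K=2\xi^2-2\xi$ and $\ch S^2K=2\xi^2+2\xi$. By Lemma \ref{lemtri} and Corollary \ref{corsix}, the class of $\cO_{V\cap U}$ in the Grothendieck group of $U$ is the restriction of a class on $P^+$ with Chern character
$$
(1-e^{-\xi})(1-e^{-2\xi})-e^{-\xi}(2\xi^2-2\xi)-e^{-2\xi}(2\xi^2+2\xi)=\frac{\xi^6}{45}+\cdots.
$$
The Chow groups of $P^+$ and $U$ agree in codimension $6$, and the assertion follows.
\end{proof}

\section{\bf Comparison of $E$ and $E'$}

We now assume that $p\geq6$ and that the cover $\kappa$ satisfies $\dim\Exc\leq p-7$. Let $U$ be the complement of $\Exc\cup\{h^0\geq6\}$. By Lemma \ref{lemhess}, condition (H) holds, and $U\cap\Sing\Xi=U\cap V$. Corollaries \ref{corsix} and \ref{corclass} give
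\begin{equation}\label{eqsing}
\dim\Sing\Xi=p-6.
\end{equation}
Let $\Xi^\circ$ be the smooth locus of $\Xi$, and let $\ad E=S^2E\otimes\lambda^{-1}$. On $\Xi^\circ$ this is the bundle of traceless endomorphisms of $E$.

\begin{proposition}\label{propE}
For any admissible cover $\kappa'$ with the same pair $(P^+,\Xi)$ there is a $\gamma\in\Pic^0(P^+)$ with $E'\simeq E\otimes\gamma$.
\end{proposition}

\begin{proof}
We have $V'\cap U\subset U\cap\Sing\Xi=V\cap U$. By Lemma \ref{lemlocal}, $V'\cap U$ is an open and closed subscheme of $V\cap U$. Both are of pure codimension $6$, and their closures have the same degree by Corollary \ref{corclass}. So they are equal.

Corollary \ref{corsix} now gives $\Lambda^2E\simeq\Lambda^2E'\otimes\alpha$ on $U$, where $\alpha=\lambda\otimes\lambda'^{-1}$. Applying Proposition \ref{proplift} to this isomorphism, to its inverse and to the two composites, we get $\Lambda^2K\simeq\Lambda^2K'\otimes\alpha$. Taking cohomology in degree $-1$ gives $\ad E\simeq\ad E'$.

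Under this isomorphism the two trace forms differ by a self-adjoint automorphism $h$ of $\ad E$. The endomorphism algebra of $\ad E$ is finite-dimensional, so $h$ has a square root which is a polynomial in $h$. Hence $\ad E$ and $\ad E'$ are isometric on $\Xi^\circ$. Their bundles of isotropic lines are $\bP(E)$ and $\bP(E')$. Therefore $E'\simeq E\otimes\gamma$ on $\Xi^\circ$, for some $\gamma\in\Pic\Xi^\circ=\Pic P^+$. Comparing determinants, we see that $\gamma\in\Pic^0(P^+)$. The isomorphism extends to $\Xi$ because both sheaves are reflexive.
\end{proof}

The infinitesimal analogue is easier.

\begin{proposition}\label{proprigid}
Every flat deformation of $E$ as a sheaf on $\Xi\times\operatorname{Spec}k[\epsilon]$ has the form $E\otimes\gamma_\epsilon$, where $\gamma_\epsilon$ is a $k[\epsilon]$-point of $\Pic^0(P^+)$.
\end{proposition}

\begin{proof}
Let $U^\circ=P^+\setminus\Sing\Xi$. By \eqref{eqS} there is an exact sequence
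$$
H^1(U^\circ,S^2K\otimes\lambda^{-1})\lra H^1(\Xi^\circ,\ad E)\lra H^3(\Xi^\circ,\cO_\Xi(-\Xi)).
$$
By \eqref{eqsing} the outer groups may be computed on $P^+$, where they vanish as in the proof of Proposition \ref{proplift}. Hence
$$
H^1(\Xi^\circ,E^*\otimes E)=H^1(\Xi^\circ,\cO)=H^1(P^+,\cO).
$$
This proves the assertion over $\Xi^\circ$. The isomorphism extends because both deformations are Cohen--Macaulay.
\end{proof}

\section{\bf Isomorphy of the coverings}

\begin{lemma}\label{lememb}
If $\gon X\geq5$, then $\psi$ is a closed immersion, and no non-zero translation preserves its image.
\end{lemma}

\begin{proof}
We first note that if $D$ is an effective divisor of degree $\leq4$ in the smooth locus of $\tX$, then
\begin{equation}\label{eqD}
D\sim\sigma D\quad\text{implies}\quad D=\sigma D.
\end{equation}
Indeed, if $h$ is a function with divisor $D-\sigma D\neq0$, then $h+\sigma^*h$ descends to a non-constant function of degree $\leq4$ on $X$.

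Suppose $\psi(x)=\psi(y)$ with $x\neq y$. If both points are smooth, this contradicts \eqref{eqD} for $D=x+\sigma y$. If only $y$ is smooth, then $y\sim\sigma y$ on the normalization of its component. But a rational component would carry only two fixed points of $\sigma$, contrary to stability. If both are nodes, the description in \ref{subsecAP} shows that they disconnect $X$. Each part contains an even number of their four branches, hence two, and so has positive genus by stability. This gives $\gon X\leq2$. Thus $\psi$ is injective.

Next let $N$ be a component of the normalization of $X$. The cover of $N$ is given by a non-trivial line bundle $\delta$ with $\delta^2\simeq\cO(B)$, where $B$ is the reduced divisor of points over nodes. The anti-invariant forms on it are the sections of $\omega_N\otimes\delta$. To see that $\psi$ is unramified, it suffices to show that $D$ imposes independent conditions on these sections whenever $D$ is a point of $N$, or a pair of points of $N$ over one node.

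If this fails, then $\cO(D)\simeq\delta(D')$ with $D'\geq0$, so $2D$ and $B+2D'$ are distinct and linearly equivalent. If $\deg D=1$, then $N$ has a pencil of degree $\leq2$ and $\deg B\leq2$, and we take $Y=N$. If $\deg D=2$, then $D\sim(B-D)+2D'$ and $\deg B\leq4$, and we let $Y$ be $N$ with the two points of $D$ identified. In both cases $Y$ has positive genus, $c(Y)\leq2$, and $Y$ has a non-constant map of degree $\leq2$ to $\bP^1$. This gives $\gon X\leq3$, a contradiction.

Finally, a non-zero translation preserving the image induces an automorphism $\rho$ of $\tX$ without fixed points. For general $x$ and $y$ the divisor $D=\rho x+\sigma x+\sigma\rho y+y$ then contradicts \eqref{eqD}.
\end{proof}

\begin{theorem}\label{thmcrit}
Let $\kappa$ be an admissible cover with $g\geq7$, $\gon X\geq5$ and $\dim\Exc\leq g-8$. Then assertions {\rm (a), (b), (c)} of Theorem \ref{thm01} hold.
\end{theorem}

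\begin{proof}
Assertion (c) is \eqref{eqsing}.

(a) By (c), $P(\kappa')$ is neither a jacobian nor a product, so $\kappa'$ is admissible. The given isomorphism identifies the two pairs $(P^+,\Xi)$. By Proposition \ref{propE} and \eqref{eqFM}, $\psi'_*L_0'$ is a translate of $\psi_*L_0$. By Lemma \ref{lememb} it is thus a line bundle on a translate $C$ of $\psi(\tX)$. The composite
$$
\cO_{\Pic^0(P^+)}\lra\psi'_*\cO_{\tX'}\hookrightarrow{\mathcal E}nd(\psi'_*L'_0)=\cO_C
$$
is surjective, so the finite map $\psi'$ is an isomorphism onto $C$. We obtain an isomorphism $u:\tX'\ra\tX$ such that $\psi u-\psi'$ is constant.

Since $\psi+\psi\sigma$ and $\psi'+\psi'\sigma'$ are constant, the automorphism $u\sigma'u^{-1}\sigma$ acts on $\psi(\tX)$ by a translation. It is the identity by Lemma \ref{lememb}, so $u$ is an isomorphism of covers. It induces the given isomorphism because the Abel--Prym curve generates $P$. Two such maps $u$ differ by a translation, so they coincide.

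(b) Let $(\tX_\epsilon,\sigma_\epsilon)$ be a first-order deformation of $\kappa$ whose polarized Prym variety is constant. Then the pair $(P^+,\Xi)$ is constant as well. By Proposition \ref{proppf} over $k[\epsilon]$, the sheaf $E_\epsilon$ is a flat deformation of $E$ on $\Xi\times\operatorname{Spec}k[\epsilon]$. By Proposition \ref{proprigid} and \eqref{eqFM} over $k[\epsilon]$, the sheaf $\psi_{\epsilon*}L_{0,\epsilon}$ is a translate of a constant family.

The scheme-theoretic support of this sheaf is $\tX_\epsilon$, since $\psi_\epsilon$ is a closed immersion. So $\tX_\epsilon$ is constant. So is $\sigma_\epsilon$, because a stable curve has no infinitesimal automorphisms. Together with (a), this shows that the fibre of $pr_g$ over $P(\kappa)$ is $\operatorname{Spec}k$. As $pr_g$ is proper \cite[Section 6]{B1}, it is a closed immersion over a neighbourhood of this point. The last claim follows because $\oR_g$ is smooth.
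\end{proof}

Theorem \ref{thm01} follows from Theorem \ref{thmcrit} and Proposition \ref{propexc}.

\section{\bf Plane curves and smooth curves}

\subsection{}
For plane curves the gonality is easy to bound, whatever the number of components.

\begin{corollary}\label{corplane}
Assertions {\rm (a), (b), (c)} hold for every admissible cover of a nodal plane curve of degree $n\geq8$. In particular, the intermediate jacobian of a complex standard conic bundle over $\bP^2$ with discriminant of degree $\geq8$ determines the discriminant curve and its double cover.
\end{corollary}

\begin{proof}
Let $f:Y\ra\bP^1$ be as in the definition of the gonality. Say $Y$ is obtained from a subcurve $W$ of degree $m\geq3$ by normalizing a set $\Delta$ of nodes. Let $D$ be a general, possibly empty, fibre of $f$. Since $h^1(\omega_Y(-D))\geq2$, the scheme $D\cup\Delta$ fails to impose independent conditions on $\omega_W=\cO_W(m-3)$. So its length is at least $m-1$, and
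$$
\deg f+\tfrac12c(Y)\geq m-1+\tfrac12m(n-m)\geq n-1.
$$
Hence Theorem \ref{thm01} applies. The intermediate jacobian of the conic bundle is the Prym variety of the admissible cover of its discriminant \cite{B2}.
\end{proof}

\subsection{}
Theorem \ref{thm02} follows from Theorem \ref{thmcrit} and the next proposition. Its proof uses the method of Castelnuovo and Accola \cite{A}.

\begin{proposition}
If $X$ is smooth of genus $g\geq11$ and $\gon X\geq5$, then $\dim\Exc\leq g-8$.
\end{proposition}

\begin{proof}
Suppose that $\Exc$ has a component of dimension $\geq g-7$. Write its general point as $\kappa^*A(F)$ with $F\geq0$, $h^0(A)\geq2$ and $d=\deg A$ minimal. Then $|A|$ is a base point free pencil, and $d\in\{5,6\}$ by \eqref{eqexc}. The map defined by $A$ is separable, since otherwise $\gon X\leq2$.

Let $A$ vary in a smooth locally closed subset $W\subset\Pic^dX$ of dimension $w$, on which $h^0(A^2)=t+3$ is constant. By the base point free pencil trick, $t=\dim T_AW^1_d\geq w$. The divisor $\kappa_*F$ lies in $|\omega_X\otimes A^{-2}|$, which has dimension $g-2d+1+t$. Hence
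$$
w+t\geq2d-8.
$$

Assume first that $d=5$ and $w\geq1$. Choose distinct $A_1,\dots,A_4\in W$. Since $5$ is prime, each of these pencils separates the points of a general divisor of any other. So a general divisor of $|A_j|$ imposes at least $j$ conditions on $A_1\otimes\cdots\otimes A_j$. Therefore the bundle $A_1\otimes\cdots\otimes A_4$, of degree $20$, has at least $11$ sections. It is special because $g\geq11$, so it equals $\omega_X$ by Clifford's theorem. This is impossible as $A_4$ moves.

In the remaining cases $t\geq2$. The degree of the map defined by $|A^2|$ is a proper divisor of $d$. If it is $2$, the image is a nondegenerate sextic in $\bP^{t+2}$ and has genus $\leq2$. If it is $3$, the image is rational. In both cases $\gon X\leq4$. So the map is birational.

Let $D\in|A|$ be general, and trivialize $A|_D$ by a section of $A$. Let $R_j$ be the image of $H^0(A^j)$ in $H^0(\cO_D)=k^d$. Then $R_1=k$, $\dim R_2=t+1$ and $R_iR_j\subset R_{i+j}$. By Riemann--Roch,
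\begin{equation}\label{eqgenus}
g=\sum_{j\geq1}(d-\dim R_j).
\end{equation}
The space $R_2$ embeds $D$ in $\bP^t$ as a spanning set. No four of its points are collinear: the line would be unique, so by transitivity of the monodromy it would contain $D$. Hence $\dim R_2^2\geq5$, and $R_2^2=k^d$ unless $(d,t)=(6,2)$. Apart from that case, \eqref{eqgenus} gives $g\leq(d-1)+2(d-1-t)\leq9$.

There remains the case $d=6$, $w=t=2$. Each $v\in T_AW$ is the coboundary of some $u\in H^0(\cO_D(D))$, because the section defining $D$ extends in the direction $v$. These $u$ form a space $Q\subset k^6$ of dimension $3$. For $j=1,2$ every $s\in H^0(A^j)$ extends in the direction $jv$. So $s\cup v=0$, which means that $su$ lifts to $H^0(A^{j+1})$. Thus $Q=R_2$ and $R_2^2\subset R_3$. It follows that $\dim R_4\geq\dim R_3\geq5$ and $R_5\supset R_2^3=k^6$. Now \eqref{eqgenus} gives $g\leq5+3+1+1=10$, a contradiction.
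\end{proof}

\begin{remark}\label{remIL}
A smooth curve of Clifford index $\geq5$ has gonality $\geq7$, so Theorem \ref{thm01} contradicts \cite[Theorem 0.1]{IL}. In that paper a map $\rho:X\ra B$ of degree $4$ is used to construct a curve $\nu:\widetilde C_1\ra B$ of degree $8$, its Prym variety $P_1$, and isogenies $s:P_1\ra P$ and $s^t:P\ra P_1$ with $ss^t=4$. From $s^*\Xi\equiv4\Xi_1$ it is inferred that $s$ is twice an isomorphism (Proposition 3.3 and Theorem 3.4 of the preprint). But this relation only shows that $\ker s$ is a maximal isotropic subgroup of $P_1[4]$.

The conclusion does fail if $\rho$ has monodromy group $S_4$ and $B$ has genus $\geq3$. Let $\eta\in JX[2]$ define $\kappa$, so that $P[2]=\kappa^*(\eta^\perp)$. The definition of $s^t$ gives $s^t\kappa^*=\nu^*\Nm_\rho$. The map $\Nm_\rho:JX[2]\ra JB[2]$ is onto, so $\Nm_\rho(\eta^\perp)$ has at least $32$ elements, whereas $\ker\nu^*$ has at most $8$. Hence $s^t$ does not kill $P[2]$, as it would if $s$ were twice an isomorphism.
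\end{remark}

\end{document}
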